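\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Supercuspidal eigenforms in $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

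\begin{abstract}
Let $p\geq5$. We show that a newform which is supercuspidal at $p$ belongs to a $p$-adic analytic family of newforms parametrized by the weight, provided its local Galois representation at $p$ is not induced. All members have the same level and the same local component at $p$. This answers the question of whether there are families of infinite slope besides those coming from twisting or complex multiplication. Newforms which are Steinberg at $p$ lie in such families as well, and along them the $\cL$-invariant is an explicit harmonic sum plus an analytic function of the weight.
\end{abstract}

\maketitle

\section{Introduction}

By the work of H. Hida \cite{Hid} and R. Coleman \cite{Col}, a modular eigenform can be deformed $p$-adically in the weight as soon as its slope, the valuation of its $U_p$-eigenvalue, is finite. The resulting families make up the eigencurve of Coleman and B. Mazur \cite{CM}. Writing $\cO_L\langle t\rangle$ for the ring of restricted power series over the integers of a finite extension $L/\Q_p$, a typical statement reads as follows.

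\begin{proposition}[\cite{Col}, \S B5]\label{coleman}
Let $f$ be a newform of weight $k\geq2$ on $\Gamma_0(M)$, where the odd prime $p$ divides $M$ exactly once. For some $L$ and $m$ there are $a_i\in\cO_L\langle t\rangle$ such that $\sum a_i(0)q^i=f$ and such that, for every integer $t\geq0$, the series $\sum a_i(t)q^i$ is an eigenform of weight $k+(p-1)p^mt$ with the same slope as $f$.
\end{proposition}

These families are cut out by the spectral theory of $U_p$, which says nothing about its kernel. Some forms of infinite slope can still be deformed, by twisting a Coleman family or by deforming a Hecke character. This leaves the forms without complex multiplication (CM) whose local component at $p$ is supercuspidal. Whether such a form lies in a family over the weight, or is even close to an eigenform in each nearby weight, has been an open question; see the introduction of \cite{Con}. Our results give, for example:

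\begin{proposition}\label{example}
Let $p=5$ and let $f$ be the newform of level $50$ attached to the elliptic curve $y^2+xy+y=x^3+x^2-3x+1$. For some $L$ and $m$ there are newforms $f_0=f,f_1,f_2,\ldots$ of level $50$, supercuspidal at $5$ and without CM, such that $f_t$ has weight $2+8\cdot5^mt$ and $t\mapsto a_\ell(f_t)$ is given by an element of $\cO_L\langle t\rangle$ for every prime $\ell\nmid10$.
\end{proposition}

Fix an isomorphism $\overline\Q_p\cong\C$. For a cuspidal newform $f$, let $\rho_f$ be its $p$-adic Galois representation and $\Pi_p(f)$ the component at $p$ of its unitary automorphic representation. If $\Pi_p(f)$ is a twist of the Steinberg representation, let $\cL(f)$ be the Fontaine--Mazur $\cL$-invariant. Put $H_j=1+\frac12+\cdots+\frac1j$, with $H_0=0$. The general result is:

\begin{theorem}\label{main}
Let $p\geq5$ and let $f$ be a cuspidal newform of weight $k\geq2$, level $M$ and character $\psi$. Suppose either that $\Pi_p(f)$ is a twist of the Steinberg representation, or that $\Pi_p(f)$ is supercuspidal and $\rho_f|_{G_{\Q_p}}$ is not induced from a quadratic extension.
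\begin{enumerate}
\item There are a finite extension $L/\Q_p$, an integer $m\geq0$ and a continuous representation
$$G_\Q\longrightarrow\GL_2(\cO_L\langle t\rangle)$$
whose value at each integer $t\geq0$ is $\rho_{f_t}$ for a cuspidal newform $f_t$ without CM, of weight $k_t=k+2(p-1)p^mt$, level $M$ and character $\psi$. Moreover $f_0=f$ and $\Pi_p(f_t)\cong\Pi_p(f)$.
\item In the Steinberg case there is $c\in L\langle t\rangle$ such that, for all integers $t\geq0$,
$$\cL(f_t)=2\,\frac{p+1}{p-1}\,H_{\lfloor k_t/2\rfloor-1}+c(t).$$
\end{enumerate}
\end{theorem}

In the Steinberg case these are not the families of Proposition \ref{coleman}, whose members other than $f$ are old at $p$. For $f$ as in that proposition, our $f_t$ is new at $p$ and has slope $k_t/2-1$.

The main work is local. A de Rham representation is the space of sections of a vector bundle on the Fargues--Fontaine curve, obtained by modifying the bundle of its $(\varphi,N)$-module at one point. We move the two Hodge--Tate weights apart by $2n$, which makes the modification deeper. Near the point, the Hodge filtration is the graph of $\log x$, of $x^\lambda$ or of an exponential, according to the type of the representation. The modified bundle therefore has a local basis made of Pad\'e approximants to one of these functions. These are hypergeometric polynomials, and on the boundary of a suitable neighbourhood they depend $p$-adically analytically on their degree, up to constants which can be absorbed. This yields an analytic surface in the local deformation space, and we intersect it with the global deformation space. The argument is carried out in Section \ref{sec:tame}, except for the local computation for wildly ramified types, which occupies Section \ref{sec:wild}.

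The closest earlier work is that of A. Conti \cite{Con}. He includes in the definition of a family the requirement that a Frobenius eigenvalue on $D_{\mathrm{pst}}$ be interpolated by a nowhere vanishing function. Under hypotheses on the residual representation, he proves that supercuspidal families in this sense have CM. Theorem \ref{main} shows that this rigidity fails without that requirement, even for families over a disc in weight space. There is no conflict, since the Frobenius eigenvalues of our $f_t$ tend to zero as $k_t$ grows. Coleman and W. Stein \cite{CS} studied the approximation of forms of infinite slope by forms of finite slope, and H. Diao and R. Liu \cite{DL} showed that they do not occur as punctures of the eigencurve. M. Emerton and V. Pa\v{s}k\={u}nas \cite{EP} proved Zariski density results for supercuspidal points of fixed weight and growing level in the full deformation space.

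On the local side, L. Berger \cite{Ber} proved local constancy in the weight for reductions of crystalline representations of fixed slope. Semistable representations have mostly been studied one weight at a time. Harmonic sums appear in their reductions in small weights, computed by C. Breuil and A. M\'ezard \cite{BM} and by A. Chitrao and E. Ghate \cite{CG}, and large $\cL$-invariants are treated in \cite{BLL}. Part (2) of the theorem implies that $\cL(f_t)\neq0$ for a set of $t$ of density one (Corollary \ref{Linv}), as one expects for all such forms in connection with the exceptional zero conjecture of \cite{MTT}.

The hypothesis $p\geq5$ is used only to quote L. Pan's modularity theorem; the local results hold for all odd $p$. We prove nothing about supercuspidal forms without CM which are locally induced, and we do not determine how far in weight space the families extend.

\section{Families of Steinberg and depth zero type}\label{sec:tame}

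Let $p$ be odd, let $G=G_{\Q_p}$ with inertia group $I$, and let $\Qb$ be the completion of the maximal unramified extension of $\Q_p$. We normalize $v(p)=1$ and $|p|=1/p$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$. The coefficient field $L$ is finite over $\Q_p$ and is enlarged when necessary. Unadorned tensor products are over $\Q_p$.

\subsection{Vector bundles and de Rham representations}

Let $A_{\inf}=W(\cO_{\C_p^\flat})$, let $p^\flat$ be a compatible system of $p$-power roots of $p$, and put
$$u=[p^\flat],\qquad x=u/p.$$
Let $Y$ be the locus $pu\neq0$ in $\operatorname{Spa}A_{\inf}$ and let $X=Y/\varphi^\Z$ be the adic Fargues--Fontaine curve. The function $1-x$ cuts out a single point $\infty\in Y$, with completed local ring $B_\dR^+$, and we also write $\infty$ for its image in $X$. The annulus
$$Y_{[a,b]}=\{|p|^b\leq|u|\leq|p|^a\}$$
is $G$-stable, and embeds in $X$ if $b<pa$. For a $\varphi$-equivariant bundle on $Y$, a section $e$ over the circle $Y_{[pa,pa]}$ and the section $\varphi(e)$ over $Y_{[a,a]}$ define the same section on $X$.

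Let $V$ be a de Rham representation of $G$ over $L$ and let $D$ be $D_{\mathrm{pst}}(V)$ with scalars extended to $\Qb$. It is a free $\Qb\otimes L$-module with actions of $\varphi$, $N$ and $G$. It determines the Weil--Deligne representation $\WD(V)$ and the $L$-vector space $D_\dR$ on which the Hodge filtration lives. We take $N(\log u)=-1$ and let $\cE$ be the $G$-equivariant bundle on $X$ which descends from $(D\otimes_{\Qb}\cO_Y[\log u])^{N=0}$. Sending $\log u$ to $\log x$ identifies its completion at $\infty$ with
$$D\otimes_{\Qb}B_\dR^+=D_\dR\otimes B_\dR^+.$$
For any filtration on $D_\dR$, let $\cE(\mathrm{Fil})$ be the bundle which equals $\cE$ away from $\infty$ and has completion $\mathrm{Fil}^0(D_\dR\otimes B_\dR)$ at $\infty$. We use the following results of \cite[Chapters 8 and 10]{FF}; see \cite[\S8.7]{KL} for the comparison of the algebraic and adic curves.

\begin{theorem}[Fargues--Fontaine]\label{FF}
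\leavevmode
\begin{enumerate}
\item $H^0(X,\cO_X)=\Q_p$ and $H^1(X,\cO_X)=0$.
\item For the Hodge filtration of $V$ one has $\cE(\mathrm{Fil})=V\otimes\cO_X$. Conversely, if $\cE(\mathrm{Fil})$ is a trivial bundle for some filtration, then $H^0(X,\cE(\mathrm{Fil}))$ is a de Rham representation with filtered module $(D,\mathrm{Fil})$.
\end{enumerate}
\end{theorem}

\subsection{Local formulation}

\begin{definition}
Let $V$ be a two-dimensional de Rham representation of $G$ with distinct Hodge--Tate weights.
\begin{enumerate}
\item $V$ is \emph{special} if $N\neq0$ on $D$.
\item $V$ is \emph{cuspidal} if $\WD(V)$ is absolutely irreducible and $V\otimes_L\overline\Q_p$ is not induced from a quadratic extension. It is then \emph{tame} if wild inertia acts on $\WD(V)$ by scalars, and \emph{wild} otherwise.
\end{enumerate}
\end{definition}

In both cases the $L$-linear endomorphisms of the $(\varphi,N,G)$-module $D$ are scalars. A cuspidal $V$ does not split on any subgroup of index at most two. A special $V$ has a semistable twist, for which $D_\dR$ has a basis $e,Ne$ with $e$ an eigenvector of $\varphi$. By weak admissibility the line of the Hodge filtration is not spanned by $Ne$. It is therefore spanned by $e+\cL(V)Ne$, which defines $\cL(V)\in L$. With our conventions a Tate curve has $\cL$-invariant $\log_p(q)/v(q)$.

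\begin{proposition}\label{local}
Let $V$ be special or cuspidal, with Hodge--Tate weights $a<b$, and write $b-a=2\mu_0+1+\epsilon$ with $\epsilon\in\{0,1\}$. There are a closed bidisc $S$ about the origin over $L$, with coordinates $(n,y)$, and a continuous representation $r:G\to\GL_2(\cO(S))$ such that:
\begin{enumerate}
\item $r_{0,0}=V$ and $\det r=\det V$;
\item if $(n,y)\in S(L)$ and $n\geq0$ is an even integer, then $r_{n,y}$ is de Rham with Hodge--Tate weights $a-n$ and $b+n$, and $\WD(r_{n,y})\cong\WD(V)$;
\item the derivative of $r$ in $y$ at the origin defines a nonzero class in $H^1_g(\Q_p,\ad^0V)$;
\item if $V$ is special, then at the points in \textup{(2)} we have
$$\cL(r_{n,y})=\cL(V)+y+2\,\frac{p+1}{p-1}\,(H_{\mu_0+n}-H_{\mu_0}).$$
\end{enumerate}
\end{proposition}

To pass to modular forms we need two global theorems. Recall that a Weil--Deligne representation is \emph{generic} if it admits no nonzero map to its twist by the cyclotomic character. By local--global compatibility \cite{Car,Sai}, the representation $\rho_f$ is generic at every prime. Hence, for $\ad\rho_f$, one has $H^1_f=H^1_g$ at $p$ and $H^1_f=H^1$ at the other primes \cite[\S1]{NT}.

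\begin{theorem}[Newton--Thorne {\cite[Theorem B]{NT}}]\label{NT}
If $f$ is a cuspidal newform of weight at least $2$ without CM, then $H^1_f(\Q,\ad\rho_f)=0$.
\end{theorem}

\begin{theorem}[Pan {\cite[Theorem 1.0.4]{Pan}}]\label{Pan}
Let $p\geq5$ and let $\rho:G_\Q\to\GL_2(\overline\Q_p)$ be continuous, irreducible, odd, unramified almost everywhere, and de Rham at $p$ with distinct Hodge--Tate weights. Then $\rho$ comes from a cuspidal eigenform up to twist.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{local}]
Choose a model $\rho:G_\Q\to\GL_2(\cO_L)$ of $\rho_f$, normalized to have Hodge--Tate weights $0,k-1$. Then $V=\rho|_G$ is special or cuspidal. In particular $f$ does not have CM. Let $\Sigma$ be the set of primes dividing $M$, which includes $p$.

Let $\mathfrak X$ and $\mathfrak X_p$ be the rigid generic fibres of the framed deformation spaces of $\bar\rho$, with determinant $\det\rho$, for $G_{\Q,\Sigma}$ and $G$. Their completed local rings at $\rho$ classify lifts of $\rho$ to Artinian $L$-algebras \cite[\S2.3]{Kis}. They therefore have presentations with $3-h^0+h^1$ generators and at most $h^2$ relations, where $h^i$ is the dimension of the relevant $H^i(\ad^0\rho)$. Locally $h^2=0$, by Tate duality and genericity. By the Euler characteristic formulas, $\mathfrak X_p$ is smooth of dimension $6$ at $\rho$ and, since $\rho$ is odd, $\mathfrak X$ has dimension at least $5$ at $\rho$.

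Take $r$ as in Proposition \ref{local}. After shrinking $S$ it is integral and congruent to $\rho|_G$, so it gives a map $S\to\mathfrak X_p$. The fibre product
$$\mathfrak Z=\mathfrak X\times_{\mathfrak X_p}S$$
has dimension at least $5+2-6=1$ at the point $(\rho,0,0)$.

Consider a tangent vector to $\mathfrak Z$ at this point with $dn=0$. It consists of a scalar $dy$ and a cocycle $\xi$ on $G_{\Q,\Sigma}$ with values in $\ad^0\rho$, whose restriction to $G$ is $dy$ times the cocycle defined by $\partial r/\partial y$. By Proposition \ref{local}(3), the class of $\xi$ lies in $H^1_f(\Q,\ad\rho)$. So $\xi$ is a coboundary by Theorem \ref{NT}, and (3) now gives $dy=0$. Thus $\xi$ is the coboundary of an element of $(\ad^0V)^G=0$. We conclude that $dn$ is injective on the tangent space. Together with the dimension bound, this shows that $\mathfrak Z$ is a smooth curve near $(\rho,0,0)$ with local coordinate $n$.

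Over a disc $|n|\leq|p|^m$ we obtain a function $y(n)$ and an integral family $\rho_n$ of representations of $G_{\Q,\Sigma}$, with $\rho_0=\rho$ and $\rho_n|_G=r_{n,y(n)}$. They are odd, since the determinant is constant. For $m$ large they remain absolutely irreducible on each of the finitely many subgroups of index two, as $\rho$ does. Put $n=(p-1)p^mt$. For an integer $t\geq0$, the representation $\rho_n\otimes\chi^n$ is de Rham with weights $0,k_t-1$. By Theorem \ref{Pan} it equals $\rho_{f_t}$ for a cuspidal newform $f_t$ of weight $k_t$, which has character $\psi$ and no CM. Proposition \ref{local}(2) and \cite{Sai} give $\Pi_p(f_t)\cong\Pi_p(f)$. As $\chi^{p-1}$ takes values in $1+p\Z_p$, the character $\chi^n$ is analytic in $t$, and we have the required representation over $\cO_L\langle t\rangle$.

It remains to check the level at $\ell\in\Sigma\setminus\{p\}$. The family $\rho_n$ has a Weil--Deligne representation at $\ell$ over the disc \cite[\S7.8]{BC}. Its restriction to inertia has finite image, and so has constant isomorphism class. If the monodromy operator is not identically zero, then inertia acts by scalars and the Frobenius eigenvalues have ratio $\ell$ at every point. By genericity the monodromy is then nonzero at $n=0$, hence on the whole disc for $m$ large. In either case the conductor at $\ell$ is constant. This proves (1), and (2) follows from Proposition \ref{local}(4), since $\mu_0+n=\lfloor k_t/2\rfloor-1$.
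\end{proof}

\subsection{Gluing and Pad\'e approximants}

Proposition \ref{local} is unaffected by twisting $V$ by a de Rham character. We may thus assume that the weights of $V$ are $-\mu_0-\epsilon$ and $\mu_0+1$. For $\mu\geq0$ and a line $\Lambda\subset D_\dR$, let $\cE(\mu,\Lambda)$ be the modification of $\cE$ with completion
\begin{equation}\label{lattice}
\Lambda\otimes\mathrm{Fil}^{-\mu-\epsilon}B_\dR+D_\dR\otimes\mathrm{Fil}^{\mu+1}B_\dR.
\end{equation}
It is the bundle attached to the filtration with line $\Lambda$ and Hodge--Tate weights $-\mu-\epsilon$, $\mu+1$.

A \emph{parameter} is a pair $(n,y)$, $p$-adically close to the origin, with $n\geq0$ an even integer and $y\in L$. We also allow the parameter $(0,\delta)$ with $\delta^2=0$, for which all coefficients are extended to $L[\delta]$. A family of elements of an $L$-Banach space indexed by the parameters is \emph{analytic} if it is given by a convergent power series in $n$ and $y$.

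We will choose lines $\Lambda_{n,y}$ such that $\Lambda_{0,0}$ is the Hodge line of $V$ and $\Lambda_{0,\delta}$ is a nonconstant deformation of it. Put $\cE_{n,y}=\cE(\mu_0+n,\Lambda_{n,y})$. The next lemma reduces the problem to finding good local bases of these bundles. Its first step is Cartan's factorization of a matrix close to the identity; compare the openness of the \'etale locus in \cite{KL10}.

\begin{lemma}\label{glue}
Let $X=U\cup U'$ be a cover by $G$-stable quasi-compact open sets with $\infty\notin U'$, and put $W=U\cap U'$. Suppose given bases $\beta_{n,y}$ of $\cE_{n,y}|_U$ over $\cO_U\otimes L$, and $G$-equivariant $L$-linear automorphisms $b_n$ of $\cE|_{U'}$, such that the family $b_n^{-1}\beta_{n,y}\in\cE(W)^2$ is analytic. Then there is a representation $r$ satisfying \textup{(1)--(3)} of Proposition \ref{local}, such that $r_{n,y}$ has $(\varphi,N,G)$-module $D$ and Hodge line $\Lambda_{n,y}$ for every parameter.
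\end{lemma}

\begin{proof}
A basis $\mathbf v$ of $V$, written as a row, is a basis of $\cE_{0,0}$. Replacing $b_n$ by $b_nb_0^{-1}$, and multiplying all $\beta_{n,y}$ by one matrix over $\cO(U)\otimes L$, we may assume that $b_0=1$ and $\beta_{0,0}=\mathbf v$. Then $b_n^{-1}\beta_{n,y}=\mathbf v(1+\gamma(n,y))$ on $W$, where $\gamma$ is a matrix over $\cO(W)\widehat\otimes\cO(S)$ vanishing at the origin. By shrinking $S$ we can make $\gamma$ as small as we wish.

Since $H^1(X,\cO_X)=0$, the difference map $\cO(U')\oplus\cO(U)\to\cO(W)$ is surjective. A surjection of Banach spaces over $\Q_p$ has a continuous linear section; choose one, say $(\tau',\tau'')$, and extend it to matrices over $\cO(W)\widehat\otimes\cO(S)$. The contraction principle gives a small solution of $\gamma''=\tau''(\gamma+\gamma\gamma'')$. Put $\gamma'=\tau'(\gamma+\gamma\gamma'')$. The matrices $g'=1+\gamma'$ on $U'$ and $g''=1+\gamma''$ on $U$ are invertible, equal $1$ at the origin, and satisfy $(1+\gamma)g''=g'$ on $W$.

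For each parameter, the bases $\beta_{n,y}g''(n,y)$ on $U$ and $b_n(\mathbf vg'(n,y))$ on $U'$ therefore glue to a basis of $\cE_{n,y}$. By Theorem \ref{FF} it spans a de Rham representation with the stated filtered module. We compute the Galois action on $U'$. If $\sigma\mathbf v=\mathbf v\rho(\sigma)$, then, because $b_n$ commutes with $\sigma$, the matrix of $\sigma$ in the new basis is the value at $(n,y)$ of
$$r(\sigma)=g'^{-1}\rho(\sigma)\sigma(g')\in\GL_2(\cO(U')\widehat\otimes\cO(S)).$$
So these power series take values in the closed subspace $L\subset\cO(U')\otimes L$ on a product of two infinite sets, and their coefficients lie in $L$. Hence the continuous cocycle $r$ is a homomorphism $G\to\GL_2(\cO(S))$.

Property (2) is now clear. The determinant of the filtered module does not depend on the parameter, which gives (1). The representation $r_{0,\delta}$ is de Rham, so its class lies in $H^1_g$. If this class were zero, some automorphism $1+\delta T$ of $D\otimes_LL[\delta]$, with $T$ an endomorphism of $D$, would carry the constant line to $\Lambda_{0,\delta}$. This is impossible because $T$ is a scalar, and (3) follows.
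\end{proof}

The bases will be built from classical polynomials. With $(a)_i=a(a+1)\cdots(a+i-1)$, put
$$J^\lambda_\mu(z)=\sum_{i\geq0}\frac{(-\mu)_i(\mu+1)_i}{(1+\lambda)_i\,i!}z^i,\qquad
Q^\lambda_\mu=\frac{(1+\lambda)_\mu}{\mu!}J^\lambda_\mu,\qquad
P_\mu(z)=\sum_{i\geq0}\frac{(-\mu)_i(\mu+1)_i}{i!}z^i.$$
These have degree $\mu$. The $P_\mu$ are rescaled Bessel polynomials, and $Q^\lambda_\mu(z)$ is the Jacobi polynomial with parameters $(\lambda,-\lambda)$ evaluated at $1-2z$. The leading coefficient of $Q^\lambda_\mu$ does not depend on $\lambda$, and by \cite[(4.1.3)]{Sze}
\begin{equation}\label{symmetry}
Q^\lambda_\mu(z)=(-1)^\mu Q^{-\lambda}_\mu(1-z).
\end{equation}
A dot denotes $\partial/\partial\lambda$ at $\lambda=0$, so that $\dot Q_\mu=H_\mu J^0_\mu+\dot J_\mu$. We consider three series $F\in L[[1/z]]$ and their diagonal Pad\'e approximants $B_\mu/A_\mu$, where $\lambda\in\Q\setminus\Z$:
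\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
F&A_\mu&B_\mu\\ \hline
-\log(1-1/z)&Q^0_\mu(z)&-2\dot Q_\mu(z)\\
(1-1/z)^\lambda&Q^{-\lambda}_\mu(z)&Q^\lambda_\mu(z)\\
\exp(-1/z)&(-1)^\mu P_\mu(-z)&P_\mu(z)
\end{array}
\end{equation}

\begin{lemma}\label{pade}
Let $U\subset X$ be an open neighbourhood of $\infty$, and suppose that $1/z\in\cO(U)\otimes L$ generates the ideal of $\infty$. Let $f_1,f_2$ be a basis of $\cE|_U$ such that $f_1+Ff_2$ generates $\Lambda\otimes B_\dR^+$, with $F$ as in \eqref{table}. Put $s_\mu=A_\mu f_1+B_\mu f_2$. Then $(s_\mu,\,z^{\epsilon-1}s_{\mu+1})$ is a basis of $\cE(\mu,\Lambda)|_U$.
\end{lemma}

\begin{proof}
We first recall why the leading term of $R_\mu=B_\mu-FA_\mu\in L((1/z))$ has degree exactly $-\mu-1$. In the second row of \eqref{table}, both $B_\mu$ and $FA_\mu$ solve the hypergeometric equation
$$z(1-z)R''+(1+\lambda-2z)R'+\mu(\mu+1)R=0.$$
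Their difference vanishes at $\lambda=0$. Differentiating in $\lambda$ thus shows that the remainder in the first row solves this equation with $\lambda=0$. In the third row, $B_\mu$ and $FA_\mu$ solve
$$z^2R''+(2z-1)R'-\mu(\mu+1)R=0.$$
For either equation, the degree $d$ of a nonzero solution satisfies $d(d+1)=\mu(\mu+1)$. The coefficient of $z^\mu$ in $R_\mu$ is zero, and $R_\mu\neq0$ because $F$ is not rational. So $d=-\mu-1$.

It follows that the polynomial $A_\mu B_{\mu+1}-A_{\mu+1}B_\mu=A_\mu R_{\mu+1}-A_{\mu+1}R_\mu$ is a nonzero constant. The two given sections therefore have determinant a constant multiple of $z^{\epsilon-1}$, and form a basis away from $\infty$. The identity $s_\mu=A_\mu(f_1+Ff_2)+R_\mu f_2$ shows that both lie in the lattice \eqref{lattice}. The determinant of that lattice is also generated by $z^{\epsilon-1}$, so they form a basis of it.
\end{proof}

\begin{lemma}\label{analytic}
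Let $\mu_1\geq0$ be an integer, let $\lambda\in\Z_{(p)}$ be zero or not an integer, and let $z$ be an element of an $L$-Banach algebra. If $z$ has spectral radius less than $1$, then $J^\lambda_{\mu_1+n}(z)$ and $\dot J_{\mu_1+n}(z)$ are analytic in $n$. If $z$ has spectral radius less than $p^{1/(p-1)}$, then so is $P_{\mu_1+n}(z)$.
\end{lemma}

\begin{proof}
The coefficient of $z^i$ in each series is a polynomial in $\mu$. Let $v_j$ be the Gauss valuation of the disc $|\mu-\mu_1|\leq|p|^j$. For $a\in\Z$ we have $v_j(\mu+a)=\min(j,v(\mu_1+a))$. Hence each of $(-\mu)_i$ and $(\mu+1)_i$ has valuation at least
$$\sum_{h=1}^j\Big\lfloor\frac i{p^h}\Big\rfloor\geq\frac{i(1-p^{-j})}{p-1}-j.$$
On the other hand $v(i!)\leq i/(p-1)$. Since $\lambda$ is rational, $v(\lambda+h)=O(\log i)$ for $1\leq h\leq i$, and so $v((1+\lambda)_i)\leq i/(p-1)+O(\log i)$. Passing from $J^0$ to $\dot J$ multiplies the coefficient by $-H_i$, whose valuation is at least $-\log i/\log p$. For fixed $j$, the coefficients of $z^i$ therefore satisfy
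$$v_j\geq-\frac{2ip^{-j}}{p-1}-O(\log i)\ \text{ for }J^\lambda\text{ and }\dot J,\qquad
v_j\geq\frac{i(1-2p^{-j})}{p-1}-O(1)\ \text{ for }P.$$
The series converge on the disc once $j$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for special and tame $V$]
Let $U$ and $U'$ be the images in $X$ of $Y_{[2/3,\,3/2]}$ and $Y_{[3/2,\,2p/3]}$, and put $z=1/(1-x)$ on $U$, so that $x=1-1/z$. Inside $U$, the overlap $W$ is the disjoint union of the two circles
$$W_0=Y_{[2/3,\,2/3]},\ \text{ where }|z|=|p|^{1/3},\qquad
W_1=Y_{[3/2,\,3/2]},\ \text{ where }|1-z|=|p|^{1/2}.$$
A linear automorphism $b$ of $D$ commuting with $N$ and $G$ defines a $G$-equivariant automorphism of $\cE|_{U'}$, through the chosen lift of $U'$ to $Y$. Seen from $U$, it acts as $b$ on $W_1$ and as $\varphi b\varphi^{-1}$ on $W_0$. Throughout, $\mu=\mu_0+n$. As $n$ is even, $(-1)^\mu$ is constant.

\emph{The special case.} After a twist of finite order, $V$ is semistable. If $\varphi e=\alpha e$, then $\cE|_U$ has the basis $g_1=e+\log u\cdot Ne$, $g_2=Ne$, with $\varphi g_1=\alpha g_1$ and $\varphi g_2=p^{-1}\alpha g_2$. Put $\Delta=H_\mu-H_{\mu_0}$, and let $\Lambda_{n,y}$ be spanned by
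$$e+\cL Ne=g_1+(\cL-\log x)g_2,\qquad\text{where }\ \cL=\cL(V)+y+2\,\frac{p+1}{p-1}\,\Delta.$$
Let $\beta_{n,y}$ be the basis given by Lemma \ref{pade} for the first row of \eqref{table}, with $f_1=g_1+\cL g_2$ and $f_2=g_2$. By \eqref{symmetry} we have two expressions
\begin{align*}
s_\mu&=J^0_\mu(z)\big(g_1+(\cL-2H_\mu)g_2\big)-2\dot J_\mu(z)g_2,\\
(-1)^\mu s_\mu&=J^0_\mu(1-z)\big(g_1+(\cL+2H_\mu)g_2\big)+2\dot J_\mu(1-z)g_2,
\end{align*}
which we use on $W_0$ and $W_1$ respectively. Take $b_n=1+\frac{4p\Delta}{p-1}N$, acting through $D$. It fixes $g_2$, and it adds to $g_1$ the vector $\frac{4\Delta}{p-1}g_2$ on $W_0$ and the vector $\frac{4p\Delta}{p-1}g_2$ on $W_1$. Applying $b_n^{-1}$ thus replaces the two constants $\cL\mp2H_\mu$ by
$$\cL-2H_\mu-\frac{4\Delta}{p-1}=\cL(V)+y-2H_{\mu_0},\qquad
\cL+2H_\mu-\frac{4p\Delta}{p-1}=\cL(V)+y+2H_{\mu_0}.$$
By Lemma \ref{analytic}, $b_n^{-1}s_\mu$ is analytic on $W$. So is $b_n^{-1}s_{\mu+1}$, because $H_{\mu+1}-H_\mu=1/(\mu+1)$ is analytic near $\mu_0$. Lemma \ref{glue} gives (1)--(3), and (4) holds by the choice of $\Lambda_{n,y}$.

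\emph{The tame case.} Wild inertia acts on $D$ by a character of odd order, which is therefore a power of the determinant. After a twist of finite order we may assume that $I$ acts through $\Gal(K/\Qb)$, where $K=\Qb(p^{1/h})$ and $p\nmid h$. Choose a Teichm\"uller root $u^{1/h}\in A_{\inf}$ with value $p^{1/h}$ at $\infty$. For $\nu\in\frac1h\Z$, let $D_\nu$ consist of the $d\in D$ such that $p^\nu d$ is fixed by $I$. Then $D$ is the direct sum of the $D_\nu$ for $\nu$ modulo $\Z$, each $D_\nu$ is stable under $G$ and $L$, and $\varphi D_\nu=D_{p\nu}$. The $G$-stable decomposition
$$D_\dR\otimes\Qb=(D\otimes_{\Qb}K)^I=\bigoplus_\nu p^\nu D_\nu$$
descends to $D_\dR$, so at most two summands are nonzero. If $p\nu\equiv\nu$ modulo $\Z$, then $D_\nu$ is a $(\varphi,G)$-submodule on which $I$ acts by scalars, and it is zero by irreducibility. Hence there are exactly two summands $D_{\nu_1}$ and $D_{\nu_2}$, and $\varphi$ exchanges them. They have $\Qb\otimes L$-bases $e_1$ and $e_2$ such that the vectors $d_i=p^{\nu_i}e_i$ form a basis of $D_\dR$.

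The Hodge line is neither $Ld_1$ nor $Ld_2$. Otherwise, let $a\in\Q_{p^2}$ act by $a$ on $D_{\nu_1}$ and by $\varphi(a)$ on $D_{\nu_2}$. This commutes with $\varphi$ and $G_{\Q_{p^2}}$ and preserves the filtration. For $a\notin\Q_p$ we would get a nonscalar semisimple endomorphism of $V|_{G_{\Q_{p^2}}}$, contrary to cuspidality. So the Hodge line is spanned by $d_1+c_0d_2$ with $c_0\neq0$.

Let $\Lambda_{n,y}$ be spanned by $d_1+(c_0+y)d_2$, and put $\lambda=\nu_1-\nu_2\in\Z_{(p)}\setminus\Z$. In $B_\dR^+$ we have $p^{-\lambda}=u^{-\lambda}x^\lambda$. So Lemma \ref{pade} applies to the second row of \eqref{table} with $f_1=e_1$ and $f_2=(c_0+y)u^{-\lambda}e_2$, and gives a basis $\beta_{n,y}$. With $c_\pm=(1\pm\lambda)_\mu/\mu!$, equation \eqref{symmetry} gives
\begin{align*}
s_\mu&=c_-J^{-\lambda}_\mu(z)f_1+c_+J^\lambda_\mu(z)f_2,\\
(-1)^\mu s_\mu&=c_+J^\lambda_\mu(1-z)f_1+c_-J^{-\lambda}_\mu(1-z)f_2.
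\end{align*}
Let $b_n$ act by $c_+$ on $D_{\nu_1}$ and by $c_-$ on $D_{\nu_2}$. Conjugation by $\varphi$ exchanges the two scalars. Thus $b_n^{-1}$ removes $c_\pm$ from the first expression on $W_0$ and from the second on $W_1$. Replacing $\mu$ by $\mu+1$ multiplies $c_\pm$ by the analytic function $(\mu+1\pm\lambda)/(\mu+1)$. By Lemma \ref{analytic} the family $b_n^{-1}\beta_{n,y}$ is analytic on $W$, and Lemma \ref{glue} applies.
\end{proof}

\subsection{Explicit consequences}

The condition that $V$ not be induced can often be read off modulo $p$.

\begin{proof}[Proof of Proposition \ref{example}]
The curve has discriminant $-2^5\cdot5^2$ and $c_4=145$. At $5$ it has potentially good reduction, and inertia acts on the Weil--Deligne representation through two inverse characters of order $6$. As $6\nmid5-1$, Frobenius exchanges them, so $f$ is supercuspidal at $5$. The point $(1,0)$ has order $5$, so the semisimplified reduction of $\rho_f|_G$ is $1\oplus\bar\chi$ with $\bar\chi$ of order $4$. This is not invariant under a nontrivial quadratic twist. Hence $\rho_f|_G$ is not induced, and Theorem \ref{main} applies.
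\end{proof}

\begin{corollary}\label{Linv}
In the Steinberg case of Theorem \ref{main}, for every $C>0$ the integers $t\geq0$ with $|\cL(f_t)|\leq C$ have density zero.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(2), it suffices to show that for each integer $a\geq0$ the set of $j$ with $v(H_j)\geq-a$ has density zero. As in \cite{EL}, we use the relation $H_j-p^{-1}H_{\lfloor j/p\rfloor}\in\Z_p$. It shows that the set $\mathcal J=\{j\geq0:v(H_j)\geq1\}$ is stable under $j\mapsto\lfloor j/p\rfloor$, and that $v(H_j)\geq-a$ implies $\lfloor j/p^{a+1}\rfloor\in\mathcal J$. No two consecutive integers lie in $\mathcal J$. By induction on $h$, it has at most $((p+1)/2)^h$ elements less than $p^h$, and the claim follows.
\end{proof}

\section{Beyond depth zero}\label{sec:wild}

It remains to prove Proposition \ref{local} when $V$ is wild. The annulus $U$ is now replaced by a small neighbourhood of $\infty$, whose size is governed by the last ramification break, and the function $x^\lambda$ is replaced by an exponential.

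\subsection{The last ramification group and Dwork's exponential}

Fix $\varpi$ with $\varpi^{p-1}=-p$; the field $\Q_p(\varpi)$ contains the $p$-th roots of unity. By B. Dwork \cite[\S4]{Dwo}, the series $\exp(\varpi(Z-Z^p))$ has radius of convergence greater than $1$, and its value at $Z=1$ is congruent to $1+\varpi$ modulo $\varpi^2$.

\begin{lemma}\label{dwork}
Let $K/\Qb$ be a finite Galois extension containing $\varpi$, whose last nontrivial ramification group $\Gamma=\langle\sigma\rangle$ has order $p$. There are a radius $r_0<1$ in $p^\Q$ and a function $w$ on $U=\{|1-x|\leq r_0\}\subset Y$ such that:
\begin{enumerate}
\item $w$ generates the ideal of $\infty$ on $U$, and on $\{|1-x|=r_0\}$ its absolute value is a constant greater than $|\varpi|$;
\item the inclusion $K^\Gamma\subset B_\dR^+$ factors through $\cO(U)$;
\item there is a primitive $p$-th root of unity $\zeta$ such that, if $i\in\Z$ and $\alpha\in K^\times$ satisfy $\sigma\alpha=\zeta^{-i}\alpha$, then $\alpha\exp(iw)\in B_\dR^+$ is the expansion of a unit of $\cO(U)$.
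\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $K$, with Eisenstein polynomial $E(T)$ over $\Qb$. Put $\eta=\sigma\pi-\pi$. Then $|\eta|<|\pi|$, the quotient $(\sigma^i\pi-\pi)/\eta$ reduces to $i$ in the residue field, and $|\tau\pi-\pi|>|\eta|$ for $\tau\notin\Gamma$. Take $d\in p^\Q$ slightly larger than $|\eta|$, and let $\DD_\pi$ be the disc $|T-\pi|\leq d$ over $K$. Define $r_0$ by
$$r_0|p|=\prod_{\tau\in\Gal(K/\Qb)}\max(d,|\tau\pi-\pi|).$$
Then $r_0<1$. Over $K$, the affinoid $\DD=\{|E(T)|\leq r_0|p|\}$ becomes the disjoint union of the conjugates of $\DD_\pi$, and the stabilizer of $\DD_\pi$ is $\Gamma$. Hence $\cO(\DD)=\cO(\DD_\pi)^\Gamma$, where $\Gamma$ acts on coefficients and fixes $T$.

Let $\pi^\flat$ be a compatible system of $p$-power roots of $\pi$. Both $E([\pi^\flat])$ and $p-u$ generate the kernel of $A_{\inf}\to\cO_{\C_p}$, so they differ by a unit of $A_{\inf}$. Thus $U$ is the inverse image of $\DD$ under $T\mapsto[\pi^\flat]$. The composite $\cO(\DD)\to\cO(U)\to B_\dR^+$ is Taylor expansion in $K[[T-\pi]]$ followed by this substitution. Since $K^\Gamma\subset\cO(\DD)$, we get (2).

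Now put
$$w=-\varpi\prod_{\tau\in\Gamma}\frac{T-\tau\pi}{\tau\eta}\in K^\Gamma[T]\subset\cO(\DD).$$
It differs from $E(T)$ by a unit on $\DD_\pi$. Where $|E(T)|=r_0|p|$, all the $|T-\tau\pi|$ with $\tau\in\Gamma$ equal $d$, so that $|w|=|\varpi|(d/|\eta|)^p$. This gives (1).

In the coordinate $Z=(T-\pi)/\eta$ we have $w=\varpi(Z-Z^p+g(Z))$, where $g$ is a polynomial with $g(0)=0$ and with coefficients of absolute value less than $1$. If $d$ is close enough to $|\eta|$, then
$$\Theta=\exp(\varpi(Z-Z^p))\exp(\varpi g(Z))$$
converges on $\DD_\pi$, and also $|pw|<|\varpi|$ there. The expansion of $\Theta$ at $\pi$ is $\exp(w)$, and $\Theta^p=\exp(pw)$ is a $\Gamma$-invariant unit. So $\sigma\Theta=\zeta\Theta$ for a $p$-th root of unity $\zeta$. Evaluating at $T=\sigma\pi$ gives $\zeta\,\Theta(\sigma\pi)=\sigma(\Theta(\pi))=1$. At that point $Z=1$, so $|\Theta(\sigma\pi)-1|=|\varpi|$ by Dwork's congruence, and $\zeta\neq1$. For $\alpha$ as in (3), the unit $\alpha\Theta^i$ is $\Gamma$-invariant and therefore lies in $\cO(\DD)^\times$.
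\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for wild $V$]
Let $K$ be obtained by adjoining $\varpi$ to the extension of $\Qb$ cut out by the projective action of $I$ on $\WD(V)$. The wild subgroup of $\Gal(K/\Qb)$ is a nontrivial finite $p$-subgroup of $\mathrm{PGL}_2(\overline\Q_p)$, hence cyclic as $p$ is odd. The last ramification group $\Gamma$ has exponent $p$, so it has order $p$, and it is normalized by $G$.

Take $U$, $w$ and $\zeta$ from Lemma \ref{dwork}. The set $U$ lies in $Y_{[1,1]}$, so it embeds in $X$. Let $U'$ be the complement in $X$ of the image of $\{|1-x|<r_0\}$. It is the union of the images of the affinoids $Y_{[3/2,\,2p/3]}$ and $Y_{[2/3,\,3/2]}\cap\{|1-x|\geq r_0\}$, and $W=\{|1-x|=r_0\}$. These sets are $G$-stable, because $G$ multiplies $p-u$ by units of $A_{\inf}$.

A lift of $\sigma$ to $I$ acts on $D$ with eigenvalues $\omega_1,\omega_2\in L$ whose ratio has order $p$. Its eigenspaces $D_1,D_2$ are free of rank one over $\Qb\otimes L$, say with bases $e_1,e_2$. They are stable under $\varphi$ and permuted by $G$. Write a generator of the Hodge line as
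$$d_0=a_1e_1+a_2e_2,\qquad a_1,a_2\in\overline{\Qb}\otimes L.$$
The ring $\overline{\Qb}\otimes L$ is a product of fields permuted transitively by $G$, and $d_0$ is fixed by $G$. If $a_1a_2$ vanished in one factor it would therefore vanish in all of them. The filtration would then split along $D_1\oplus D_2$, and $V$ would split on a subgroup of index at most two. So $a_1$ and $a_2$ are units.

Complete $d_0$ to a basis $d_0,d_1$ of $D_\dR$ and let $\Lambda_{n,y}$ be spanned by $d_0+yd_1$. For small $y$ this vector is a unit multiple of $e_1+\alpha_ye_2$, where $\alpha_y$ is a unit depending analytically on $y$. Since $d_0+yd_1$ is fixed by $I$, we have $\alpha_y\in K\otimes L$ and $\sigma\alpha_y=(1\otimes\omega_1/\omega_2)\alpha_y$.

In each field factor of $K^\Gamma\otimes L$, we have $1\otimes\omega_1/\omega_2=\zeta^{-i}\otimes1$ for a unique $i\in\{1,\ldots,p-1\}$. By Lemma \ref{dwork}(2) the ring $\cO(U)\otimes L$ decomposes accordingly, and we define $1/z$ to be $iw$ in the corresponding factor. Choose $\alpha^{(i)}\in K^\times$ with $\sigma\alpha^{(i)}=\zeta^{-i}\alpha^{(i)}$. In that factor $\alpha_y/\alpha^{(i)}$ is $\Gamma$-invariant. Parts (2) and (3) of the lemma now show that
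$$\alpha_y=\gamma_y\exp(-1/z)\quad\text{in }B_\dR^+\otimes L,$$
where $\gamma_y$ is an analytic family of units of $\cO(U)\otimes L$.

Lemma \ref{pade} applies to the third row of \eqref{table} with $f_1=e_1$ and $f_2=\gamma_ye_2$, and gives bases $\beta_{n,y}$. By Lemma \ref{dwork}(1), the spectral radius of $z$ on $W$ is less than $|\varpi|^{-1}=p^{1/(p-1)}$. Lemma \ref{analytic} shows that $\beta_{n,y}$ is analytic on $W$, and Lemma \ref{glue} applies with $b_n=1$. This completes the proof of Proposition \ref{local}, and with it that of Theorem \ref{main}.
\end{proof}

\end{document}
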